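\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\dom}{\mathop{\rm dom}}
\newcommand{\st}{\mathop{\rm st}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\qed}{\hfill{$\dashv$}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Lusin arrays and Nyikos's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is consistent that every separable, first countable, countably compact
Hausdorff space is compact. This answers a question of Nyikos. The proof
forces a Lusin-type inseparability between a countable family of sequences
and a family of $\aleph_2$ sets.
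\end{abstract}

\section{Preface}

For sets of natural numbers, $A\subseteq^* B$ ($B$ almost includes $A$) means
that $A\setminus B$ is finite. Two families of such sets are {\em separated}
if some set almost includes each member of the first and is almost disjoint
from each member of the second. Lusin found an almost disjoint family of size
$\aleph_1$ no two uncountable parts of which are separated. Abraham and Shelah
\cite{AS} showed that under Martin's Axiom and $\neg CH$, though not under
$CH$, every such family decomposes into countably many families of Lusin's
kind. Inseparability matters in topology because it obstructs the addition of
limit points; Dow \cite{Dow} used Lusin families in this way. We shall force
an obstruction of this sort against the following class of spaces.

All spaces are Hausdorff. A {\em Nyikos space} is a separable, first
countable, countably compact space which is not compact. (First countable,
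countably compact spaces are regular and sequentially compact.) There is a
Nyikos space if ${\mathfrak t}=\aleph_1$, by the construction of Franklin and
Rajagopalan \cite{FR}. There is also one if ${\mathfrak b}={\mathfrak c}$, by
Ostaszewski's method as developed by van Douwen \cite{vD}: limit points are
added one at a time, and this is possible because a countable family can be
separated from fewer than $\mathfrak b$ sets that are almost disjoint from
its members. So a Nyikos space exists whenever ${\mathfrak c}\leq\aleph_2$.
Does one exist in $ZFC$? This is Nyikos's problem; see \cite{Ny1,Ny2} for its
history and for partial results, such as the absence of normal examples under
$PFA$. The answer is negative.

\begin{theorem}\label{main}
If $ZFC$ is consistent, then so is $ZFC+{\mathfrak c}=\aleph_3+$ ``every
separable, first countable, countably compact space is compact''.
\end{theorem}

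Equivalently, in our model every countable subset of a first countable,
countably compact space has compact closure. By the results just quoted, the
existence of a Nyikos space is independent of $ZFC$, and $\aleph_3$ is the
least possible value of the continuum in the theorem.

Given a potential Nyikos space, we add countably many sequences in it, and we
find $\aleph_2$ pairs of sets, the two members of each pair having disjoint
closures. These are inseparable in a strong sense: a set which catches
infinitely many terms of infinitely many of the sequences meets both members
of all but $\aleph_1$ of the pairs. Hence the cluster points of the sequences
cannot accumulate at a point of countable character.

The inseparability is tied to an unbounded family of size $\aleph_2$, which
has to survive while we build a $P_{\aleph_3}$-point. Preserving an unbounded
family along coherent ultrafilters is an idea of Blass and Shelah \cite{BS}
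(see also \cite{BF}). Instead of their matrix of models we use a notion of
largeness, akin to Shelah's creatures \cite{Sh} and to Laflamme's trees of
blocks \cite{La}. We also borrow Nash-Williams's argument \cite{NW}, the
end-homogeneous sequences of Erd\H{o}s and Rado, and the ranks of Baumgartner
and Dordal \cite{BD}.

\section{Proofs}

Assume $GCH+\diamondsuit(S)$ in the ground model, where
$S=\{\delta\mid\omega_2<\delta<\omega_3,\ {\rm cf}(\delta)=\omega_2\}$. We
shall force with a finite support iteration of $\sigma$-centered posets, of
length $\omega_3$. The letters $i,j,k$ denote ordinals below $\omega_2$. After
describing the first $\omega_2$ steps, we list the properties required of the
final model and show that they suffice. The rest of the iteration is defined
last.

\subsection{Large sets have a Ramsey property}

Step $j<\omega_2$ adds an infinite set $C_j\subseteq\omega$ with $0\in C_j$
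and $C_j\subseteq^*C_i$ for $i<j$. We require, for each $f\in\omega^\omega$ in
the preceding model, that $f(a)<b$ for all but finitely many pairs $a<b$ of
successive members of $C_j$. A condition is an initial segment of $C_j$
together with finitely many of these demands, which all further members must
obey. Let $W_j$ be the model after step $j$, and $W$ the model after all these
steps. Each $W_j$ satisfies $CH$. From now on we work in c.c.c.\ extensions of
$W$.

A {\em $j$-interval} is an interval $[a,b)$ between successive members of
$C_j$. The one containing $y$ is denoted
\[ I_j(y)=[a_j(y),b_j(y)). \]
``Late'' finite sets are those with sufficiently large minimum. Thus for $i<j$
every late $i$-interval is included in a $j$-interval.

A {\em shape} is a family of nonempty finite subsets of $\omega$, given
together with a construction by the following clauses.
\begin{enumerate}
\item The family of singletons is a shape of level $0$.
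\item A {\em tail} $\{u\in\tau\mid\min u\geq m\}$ of a shape $\tau$ is a shape
of the same level.
\item A {\em $j$-rule} is a function $R\in W_j$ that assigns to each finite
increasing sequence of $j$-intervals either a shape of level $\leq j$ (which
it {\em calls}) or the word ``stop''. It does not stop at the empty sequence,
but stops at some initial segment of every infinite sequence. A {\em run} of
$R$ is a set $u_0\cup\dots\cup u_{n-1}$ where $u_l\subseteq J_l$ for
$j$-intervals $J_0<\dots<J_{n-1}$, and $u_l\in R(J_0,\dots,J_{l-1})$. It is
{\em complete} if $R$ stops at $(J_0,\dots,J_{n-1})$. The complete runs that
lie in a single $(j+1)$-interval form a shape of level $j+1$, the {\em shape
of $R$}.
\end{enumerate}
The set of shapes of level $\leq j$ belongs to $W_j$ and has size at most
$\aleph_1$. Late members of such a shape lie in a single $j$-interval. Every
shape of level $\leq j+1$ has a tail in common with the shape of a $j$-rule;
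if its level is $\leq j$, use the rule that calls it once and stops.

\begin{lemma}\label{shapes}
\begin{enumerate}
\item[(a)] Every shape has arbitrarily late members.
\item[(b)] Given finitely many shapes of level $\leq j$, there is a shape of
level $\leq j$ whose members include members of each of them.
\item[(c)] Given shapes $\tau_q$ $(q<\omega)$ of level $\leq j$, there is a
shape $\sigma$ of level $j+1$ such that, for each $q$, every late member of
$\sigma$ includes a member of $\tau_q$.
\end{enumerate}
\end{lemma}
{\bf Proof.} (a) By induction on the level, a $j$-rule has a complete run
above any $a$. A bound for such a run is a function of $a$ in $W_j$, so every
late $(j+1)$-interval includes one.

(b) If the largest of the levels is $0$ take a tail. If it is $i+1$, represent
the shapes by $i$-rules, perform these one after another, and take a tail.

(c) By the c.c.c., some list $\langle\sigma_q\mid q<\omega\rangle\in W_j$ of
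shapes of level $\leq j$ contains all the given ones. Use the rule that calls
a singleton and then, if this lies in $J$, calls
$\sigma_0,\dots,\sigma_{\max J}$. \qed

Write $\rho'\to(\rho)^\tau$ if for every coloring of $\tau$ with two colors,
every member of $\rho'$ includes a member $u$ of $\rho$ which is {\em
homogeneous}: all members of $\tau$ included in $u$ have the same color. This
relation is absolute.

\begin{lemma}\label{ramsey}
For all shapes $\tau,\rho$ of level $\leq j$ there is a shape $\rho'$ of level
$\leq j$ with $\rho'\to(\rho)^\tau$.
\end{lemma}
{\bf Proof.} By induction on $j$. Only the case $j=i+1$ needs an argument.
Since $\rho'$ can be replaced with a tail, we may assume that $\tau$ and
$\rho$ are the shapes of $i$-rules $R$ and $Q$. Work in $W_i$.

For $a<\omega$ let $s$ range over the finitely many sequences of $i$-intervals
below $a$, and ignore the value ``stop''. By induction and Lemma
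\ref{shapes}(b) there are shapes $\rho^a_l$ $(l\leq2^a)$ of level $\leq i$
such that the members of $\rho^a_0$ include members of each $Q(s)$, and
$\rho^a_{l+1}\to(\rho^a_l)^{R(s)}$ for each $s$. For $i$-intervals
$J_0<J_1<\cdots$ put $m_0=0$ and $m_{n+1}=\max J_n+1$. An {\em $n$-th block}
is a subset of $J_n$ that belongs to $\rho^{a}_{2^a}$, where $a=m_n$.

Suppose that an $n$-th block $v_n$ is given for every $n$, and that $\chi$
colors the complete runs of $R$ inside $v=\bigcup_nv_n$. We claim that $v$
includes a homogeneous complete run of $Q$. Fix a nonprincipal ultrafilter on
$\omega$. Well-order the incomplete runs of $R$ inside $v$ so that each comes
after its proper extensions. We extend $\chi$ to them in this order, shrinking
the blocks as we go. At the turn of $t$, let $s$ be its sequence of intervals.
For every $n$ with $t\subseteq m_n$, shrink the current $v_n$ from a member of
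$\rho^{m_n}_{l+1}$ to a member of $\rho^{m_n}_l$ on which the coloring
$u\mapsto\chi(t\cup u)$ of $R(s)$ has a constant value $\chi_n(t)$. Let
$\chi(t)$ be the limit of the $\chi_n(t)$ along the ultrafilter. The $n$-th
block is shrunk at most $2^{m_n}$ times, so this can be carried out.

Now choose $n_0<n_1<\cdots$ such that $\chi_{n_l}(t)=\chi(t)$ for all
incomplete runs $t$ inside the previously chosen blocks. Every run of $R$
inside the union of the shrunken $v_{n_l}$ has color $\chi(\emptyset)$, and
this union includes a complete run of $Q$. The claim follows.

Let $\rho'$ be the shape of the rule that calls successive blocks, and stops
at $(J_0,\dots,J_n)$ if for every choice of blocks in these intervals and
every coloring there is a homogeneous complete run of $Q$ in the union of the
blocks. By the claim and K\"onig's lemma, it stops along every infinite
sequence. \qed

A subset of $\omega$ is {\em large} if it includes a member of every shape.
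This is absolute and is unaffected by finite changes. The set $\omega$ is
large, and the sets that are not large form an ideal (apply Lemma \ref{ramsey}
to the singletons).

We shall need to substitute for the lower parts of a shape. Suppose that
$\theta\in W_k$ assigns to each shape $\sigma$ of level $\leq k$ a shape
$\theta(\sigma)$ of level $\leq k$, each member of which lies in a single
$k$-interval. Put $\tau^\theta=\theta(\tau)$ if $\tau$ has level $\leq k$.
Otherwise $\tau$ is the tail above some $m$ of the shape of a $j$-rule $R$,
with $j\geq k$. Let $m'\geq m$ be the first member of $C_k$ with
$(C_j\cup C_{j+1})\setminus m'\subseteq C_k$, and let $\tau^\theta$ be the tail
above $m'$ of the shape of the rule $s\mapsto R(s)^\theta$. An immediate
induction gives the following.
\begin{equation}\label{subst}
\begin{minipage}{118mm}
If $v\in\tau^\theta$, then for each $k$-interval $I$ that meets $v$ we have
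$v\cap I\in\theta(\sigma_I)$, where $\sigma_I$ occurs in the construction of
$\tau$. Replacing each $v\cap I$ by a member of $\sigma_I$ inside $I$ gives a
member of $\tau$. Replacing it by a member of $\theta'(\sigma_I)$ inside $I$,
for another such map $\theta'$, gives a member of $\tau^{\theta'}$.
\end{minipage}
\end{equation}

\begin{lemma}\label{down}
Let ${\rm cf}(k)=\omega_1$. For every shape $\tau$ there are a shape $\sigma$
of level $<k$ and a shape $\tau'$ with the following property. If $v\in\tau'$
and a member of $\sigma$ is chosen inside each $k$-interval that meets $v$,
then the union of the chosen sets includes a member of $\tau$.
\end{lemma}
{\bf Proof.} Only countably many shapes of level $\leq k$ occur in the
construction of $\tau$, and their levels are bounded by some $j<k$. Take the
list $\langle\sigma_q\rangle\in W_j$ and the shape $\sigma$ from the proof of
Lemma \ref{shapes}(c). Let $\tau'=\tau^\theta$, where $\theta(\sigma_q)$
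consists of the singletons above $\min(C_k\setminus q)$. \qed

\subsection{Five properties of an ultrafilter}

All functions considered below are defined on subsets of $\omega$ and have
hereditarily finite values. Let $T$ be a nonempty set of finite functions,
closed under restrictions. A number $n$ {\em cuts} $T$ if $t\in T$ whenever
both $t\rest n$ and $t\setminus(t\rest n)$ are in $T$. We say that $T$ is {\em
$k$-local} if all but finitely many members of $C_k$ cut it, and that it is a
{\em local family} if this holds for some $k$ (and hence for all larger $k$).
Local families are closed under finite intersections. $T$ is {\em big} if for
each shape $\tau$ some member of $T$ has its domain in $\tau$. It is {\em big
on $B$} if these domains can be taken inside $B$. Finite sets may be regarded
as constant functions.

Fix an ultrafilter $U$ on $\omega$. ``Almost all'' and ``a.e.'' refer to $U$.
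A function $s$ {\em satisfies} $T$ if for some $B\in U$ we have
$s\rest u\in T$ for all finite $u\subseteq B$. The first three properties are
these.
\begin{enumerate}
\item[(U1)] $U$ consists of large sets, and any $\aleph_1$ members of $U$
almost include a single member of $U$.
\item[(U2)] For each $h\in\omega^\omega$ and all sufficiently large $k$,
$h(y)<b_k(y)$ a.e.
\item[(U3)] Given at most $\aleph_1$ local families, if each finite
intersection of them is big on every $B\in U$, then some function satisfies
them all.
\end{enumerate}
Note that (U3) applies whenever each finite intersection is satisfied by some
function.

\begin{lemma}\label{facts}
Assume (U1)--(U3).
\begin{enumerate}
\item[(a)] If $B\in U$ and $\sigma$ has level $\leq k$, then the union of the
$k$-intervals $I$ for which $B\cap I$ includes a member of $\sigma$ is in $U$.
\item[(b)] For all $B\in U$, $j$ and $n$, almost every $y$ is preceded inside
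$I_{j+1}(y)$ by at least $n$ many $j$-intervals that meet $B$.
\item[(c)] Given $h\in\omega^\omega$ and $B_n\in U$ $(n<\omega)$, for all
sufficiently large $j$ we have $h(a_j(y))\leq y$ and $y\in B_{a_j(y)}$ a.e.
\item[(d)] Every two-coloring of a shape has a homogeneous set in $U$.
\item[(e)] Let ${\rm cf}(k)=\omega_1$ and let $T$ be a $k$-local family of
sets. Suppose that for each shape $\sigma$ of level $<k$ there is a set in $U$
inside which all members of $\sigma$ are in $T$. Then all finite subsets of
some $B\in U$ are in $T$.
\end{enumerate}
\end{lemma}
{\bf Proof.} In (a), the part of $B$ outside this union includes no late
member of $\sigma$. In (b), the exceptional members of $B$ include no late
member of the shape of the $j$-rule that calls $n+1$ singletons. So neither
set is large.

For (c) we may assume that $h$ is increasing and that, for some $B\in U$,
$B\setminus h(n)\subseteq B_n$ for all $n$. Take $i$ with $h<b_i$ a.e. By (b),
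for almost all $y$ there is $y'\in[a_{i+1}(y),a_i(y))$ with $h(y')<b_i(y')$.
Then $h(a_{i+1}(y))\leq y$, and so every $j>i$ works.

For (d), consider the two local families of finite sets that are homogeneous
in either color. By Lemmas \ref{shapes}(b) and \ref{ramsey}, one of them is
big on every $B\in U$. Apply (U3).

For (e), let $B\in U$ and $\tau$ be given, and take $\sigma,\tau'$ from Lemma
\ref{down}. Shrink $B$ so that all members of $\sigma$ inside it are in $T$.
The union in (a) includes a late $v\in\tau'$. Choose a member of $\sigma$
inside $B\cap I$ for each $k$-interval $I$ that meets $v$. Their union is in
$T$ and includes a member of $\tau$. So (U3) applies. \qed

A local family $T$ is a {\em diagonal} of $\langle T_q\mid q<\omega\rangle$
if, for each $q$, all members of $T$ with late domain are in $T_q$. If the
$T_q$ are decreasing and $j$-local, then
\[ \Delta_j(T_q)=\{t\mid t\rest I\in T_{\min I}\mbox{ for every
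$j$-interval }I\} \]
is a diagonal. By Lemma \ref{facts}(c), a function that satisfies every $T_q$
satisfies $\Delta_j(T_q)$ for all sufficiently large $j$.

A {\em selector} is a function $s$ with values in $\omega$ and $s(y)\leq y$;
it is total unless said to be finite. Let $\prec$ be a strict partial order on
$\omega$ and $H$ a local family of finite selectors. For $r\geq1$, an {\em
$r$-stack from $H$} is a function $y\mapsto(t_0(y),\dots,t_{r-1}(y))$, where
the $t_l\in H$ have a common domain and $t_0(y)\succ\dots\succ t_{r-1}(y)$ on
it.

Let $\calE$ be a set of pairs of subsets of $\omega$. A {\em Ramsey filter for
$\calE$} consists of an order $\prec$ and a nonempty set $p$ of local families
of finite selectors, closed under finite intersections, with the following
properties.
\begin{enumerate}
\item[(R1)] Every $\omega$-sequence from $p$ has a diagonal in $p$.
\item[(R2)] For every shape $\rho$, every $r$ and every set $Y$, there is
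$H\in p$ such that either all or none of the $r$-stacks from $H$ with domain
in $\rho$ belong to $Y$.
\item[(R3)] For every $p_0\subseteq p$ of size at most $\aleph_1$ there is
$(E_0,E_1)\in\calE$ such that the following holds for each $n\geq 1$. There
are selectors $s_1\prec\dots\prec s_{2n}$ (a.e.) that satisfy all members of
$p_0$, the first $n$ with values in $E_0$ a.e.\ and the others with values in
$E_1$ a.e. Moreover, for some $L\in p$, $s_{2n}(y)\prec t(y)$ whenever
$t\in L$ and $y\in\dom t$.
\end{enumerate}

A {\em code} is a function $c$ such that $c(y)$ is a sequence of length $y$ of
numbers $\leq y$. A {\em Lusin array for $\calE$} is an infinite code $c$ such
that for unboundedly many $j$ there is $(E_0,E_1)\in\calE$ for which all but
finitely many $y\in\dom c$ satisfy
\begin{equation}\label{segments}
c(y)(l)\in E_m\quad\mbox{whenever $m<2$ and }
a_{j+m+1}(y)\leq l<a_{j+m}(y).
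\end{equation}
The remaining two properties can now be stated.
\begin{enumerate}
\item[(U4)] Any $\aleph_2$ members of $U$ almost include a single member of
$U$.
\item[(U5)] For every $\calE$ and every set $\calP$ of local families there is
an inner model $N\supseteq W$ with the following properties. It contains
$U\cap N$, $\calE\cap N$ and $\calP\cap N$, and satisfies $ZFC$,
${\mathfrak c}=\aleph_2$ and (U1)--(U3). With these three predicates,
$H(\omega_2)^N$ is an elementary substructure of $H(\omega_2)$. Finally, if in
$N$ there is a Ramsey filter for $\calE\cap N$, then there is a Lusin array
for $\calE$.
\end{enumerate}

\subsection{Every sequence has a $U$-limit}

Assume (U1)--(U5) in this subsection and the next, and let $X$ be a first
countable, countably compact space. For $d:\omega\to X$ let $\calE_d$ be the
set of pairs $(E_0,E_1)$ such that $d[E_0]$ and $d[E_1]$ have disjoint
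closures.

\begin{lemma}\label{noarray}
There is no Lusin array for $\calE_d$.
\end{lemma}
{\bf Proof.} Suppose that $c$ is one. Let $x_l$ be a cluster point of the
sequence $\langle d(c(y)(l))\mid l<y\in\dom c\rangle$, and let $x$ be a
cluster point of $\langle x_l\mid l<\omega\rangle$. Consider an open
neighborhood $O$ of $x$. Say that $y$ is a witness for $l$ if
$d(c(y)(l))\in O$. Infinitely many $l$ are {\em good}, that is, have
infinitely many witnesses. Choose $h$ so that $[a,h(a)]$ contains a good
number, and also a witness for each good $l\leq a$.

Let $j$ be large enough that $B=\{y\mid h(y)<b_j(y)\}\in U$. Then $B$ has
arbitrarily late members $y_1<y_2$ in different $j$-intervals of one
$(j+1)$-interval. Take a good $l\in[y_1,b_j(y_1))$ and a witness
$y\in[y_2,b_j(y_2))$ for it. Since $a_{j+1}(y)\leq l<a_j(y)$, and the same
argument applies to $j+1$, we see that $O$ meets both $d[E_0]$ and $d[E_1]$
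for any pair that satisfies (\ref{segments}) at $j$.

Choosing $j$ large enough for a countable base at $x$, we find that $x$ is in
both closures, which is impossible. \qed

\begin{lemma}\label{limits}
Every $d:\omega\to X$ has a limit along $U$.
\end{lemma}
{\bf Proof.} Suppose not. Call an infinite set $Z$ {\em $i$-convergent} if
$d\rest Z$ converges and $Z$ meets $I_i(y)$ for almost all $y$. By sequential
compactness and (U2), every infinite set has a subset that is $i$-convergent
for some $i$. There is a single $i$ such that every $B\in U$ has an
$i$-convergent subset, since otherwise (U4) would give an infinite set almost
included in a counterexample for each $i$. Fix this $i$.

Every $B\in U$ even has $i$-convergent subsets $E_0,E_1$ with
$(E_0,E_1)\in\calE_d$. For this, choose $E_0$, and an open neighborhood $O$ of
its limit with $d^{-1}[O]\notin U$. Remove finitely many points so that
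$d[E_0]\subseteq O$, and choose $E_1\subseteq B\setminus d^{-1}[O]$.

Take $N$ from (U5) for $\calE_d$. The last statement holds in $N$ by
elementarity. We work in $N$ and define a Ramsey filter, which will contradict
Lemma \ref{noarray}. Let $y\prec y'$ mean that $I_i(y)$ precedes $I_i(y')$.
For $B\in U$ let $H_B$ consist of the finite selectors $t$ with domain
included in $B$ that are constant on each $(i+1)$-interval and satisfy
\[ t(y)\in B\cap I_{i+1}(y)\quad\mbox{and}\quad t(y)\prec y. \]
Put $p=\{H_B\mid B\in U\}$. Property (R1) follows from (U1).

To prove (R2), let $\rho$, $r$ and $Y$ be given. In $W_{i+1}$ choose, for each
shape $\sigma$ of level $\leq i+1$, an $i$-rule $R_\sigma$ whose shape has a
tail $\theta(\sigma)\subseteq\sigma$. Let $\theta'(\sigma)$ be the shape of
the $i$-rule that calls $r$ singletons and then performs $R_\sigma$. We have
$\rho^\theta\subseteq\rho$. By Lemma \ref{facts}(d), and since the members of
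$U$ are large, all members of $\rho$ inside some $B\in U$ belong to
$\rho^\theta$.

Consider an $r$-stack from $H_B$ with domain $u\in\rho$. Let $v$ consist of
$u$ and all numbers that occur in the values of the stack. Then $v\subseteq
B$, and $v\in\rho^{\theta'}$ by (\ref{subst}). The stack can be recovered from
$v$, because its values are given by the first $r$ members of $v$ in each
$(i+1)$-interval. So membership in $Y$ defines a coloring of $\rho^{\theta'}$,
and it suffices to shrink $B$ to a homogeneous set.

To prove (R3), take $B\in U$ almost included in the sets that define the
members of $p_0$, and take $E_0,E_1\subseteq B$ as above. The union of the
$i$-intervals that meet both $E_0$ and $E_1$ is in $U$. By Lemma
\ref{facts}(b), so is the set $B'$ of those $y$ that are preceded in
$I_{i+1}(y)$ by at least $2n$ such intervals. For $y\in B'$ let $s_l(y)$ be
the first member of $E_0$ (if $l\leq n$) or of $E_1$ (if $l>n$) in the $l$-th
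such interval of $I_{i+1}(y)$. These selectors and $L=H_{B'}$ are as
required. \qed

\subsection{Separable $\Rightarrow$ compact}

Suppose now that $d:\omega\to X$ has dense range and that $X$ is not compact.
We shall again produce a Ramsey filter for $\calE_d$ in the model given by
(U5).

For a selector $s$ let $\st(s)$ be the $U$-limit of $d\circ s$. Every point of
$X$ has this form, because a convergent sequence from $d[\omega]$ can be
slowed down. For a local family $D$ let $[D]$ be the set of selectors that
satisfy it, and $\st[D]$ the set of their limits. Applying (U3) to given local
families, together with the families of selectors into $d^{-1}[O]$ for $O$ in
a countable base at $x$, we obtain the following.
\begin{equation}\label{sat}
\begin{minipage}{118mm}
Let $\calD$ be a set of at most $\aleph_1$ local families, closed under finite
intersections. If $x$ is in the closure of $\st[D]$ for each $D\in\calD$, then
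$x=\st(s)$ for some $s$ that satisfies all members of $\calD$.
\end{minipage}
\end{equation}
In particular $\st[D]$ is closed.

Recall that $\langle x_\alpha\mid\alpha<\omega_1\rangle$ is a {\em free
sequence} if, for every $\gamma$, the sets $\{x_\alpha\mid\alpha<\gamma\}$ and
$\{x_\alpha\mid\alpha\geq\gamma\}$ have disjoint closures. We fix a family
$\calG$ of nonempty closed sets, closed under finite intersections, with
$\bigcap\calG=\emptyset$. There are two cases.

\noindent{\bf Case 1}: $X$ has a free sequence. Let $\calG$ consist of the
closures of its final segments. Their intersection is empty since $X$ is first
countable.

\noindent{\bf Case 2}: there is no free sequence. Let $\calG$ be any such
family.

A set of selectors is {\em positive} if the closure of the set of their limits
meets every member of $\calG$. A local family $D$ is positive if $[D]$ is. A
{\em state} is a nonempty set of at most $\aleph_1$ positive local families of
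finite selectors, closed under finite intersections. The family of all finite
selectors forms a state by itself.

Given a state $\calD$, fix an ultrafilter $\mathfrak u$ on the set of
selectors that contains $[D]$ for each $D\in\calD$ and $\{s\mid\st(s)\in G\}$
for each $G\in\calG$.

\begin{claim}\label{sequence}
Selectors $s_\alpha$ $(\alpha<\omega_1)$ can be chosen by recursion so that
every final segment of the sequence is positive, and every $D\in\calD$ is
satisfied by a final segment. At each step we may also require $s_\alpha$ to
satisfy countably many local families $T$ with $[T]\in\mathfrak u$.
\end{claim}
{\bf Proof.} Let $[T_n]\in\mathfrak u$ and $G_n\in\calG$ for $n<\omega$. The
closed sets $\st[T_0\cap\dots\cap T_n]\cap G_0\cap\dots\cap G_n$ are nonempty,
so they have a common point. By (\ref{sat}), some selector satisfies every
$T_n$ and has its limit in every $G_n$. Thus countably many demands of either
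kind can be met at each step. This takes care of $\calD$. In Case 1 it also
takes care of positivity, since then $|\calG|=\aleph_1$.

In Case 2, whenever $\beta<\gamma$ and the closure of
$\{\st(s_\alpha)\mid\beta\leq\alpha<\gamma\}$ misses a member of $\calG$, we
fix such a member and require it to contain $\st(s_\alpha)$ for all
$\alpha\geq\gamma$. If the final segment starting at $\beta$ were not
positive, its limits would then form a free sequence. \qed

\begin{claim}\label{diagonal}
Every $\omega$-sequence from a state has a diagonal in a larger state.
\end{claim}
{\bf Proof.} We may assume that the sequence $\langle D_q\rangle$ is
decreasing. Take $s_\alpha$ as above, each satisfying every $D_q$. For large
$j$ they all satisfy $\Delta_j(D_q)$, so this family can be added to the
state. \qed

In the next claim, stacks refer to the usual order of $\omega$.

\begin{claim}\label{homog}
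Let $\calD$ be a state and $D\in\calD$. Let $S_0,S_1$ be local families such
that, whenever $s_0>\dots>s_{r-1}$ (a.e.) satisfy $D$, the function
$y\mapsto(s_0(y),\dots,s_{r-1}(y))$ satisfies $S_0$ or $S_1$. Then there are
$\varepsilon<2$ and a member $H$ of a larger state such that every $r$-stack
from $H$ is in $S_\varepsilon$.
\end{claim}
{\bf Proof.} By induction on $r$. For $r=1$, let $\mathfrak u$ choose
$\varepsilon$. Suppose that $r>1$, and choose $s_\alpha\in[D]$ by Claim
\ref{sequence} with two further kinds of demands.

First, for each $\alpha$, either $\mathfrak u$-most selectors are a.e.\ above
$s_\alpha$ or $\mathfrak u$-most are a.e.\ below it. (Equality is excluded
since $\bigcap\calG=\emptyset$.) We put all later terms on that side. Second,
if $r-1$ terms have the same side, then $\mathfrak u$ selects an $\varepsilon$
such that these terms and a further selector, arranged in decreasing order,
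satisfy $S_\varepsilon$. We require this of all later terms.

Divide the indices according to their sides. One of the two parts, $\Gamma$,
still has all its final segments positive. The sequence
$\langle s_\alpha\mid\alpha\in\Gamma\rangle$ is monotone modulo $U$, and there
is $\chi:[\Gamma]^{r-1}\to2$ such that the tuple with indices
$\alpha_1<\dots<\alpha_r$, arranged in decreasing order, satisfies
$S_{\chi(\alpha_1,\dots,\alpha_{r-1})}$.

To use the inductive hypothesis we must express $\chi$ by local families. For
each finite $F\subseteq\Gamma$ let $B_F\in U$ witness all these inequalities
and satisfactions for indices in $F$. Let $B\in U$ be almost included in every
$B_F$. Take $k$ such that $S_0,S_1$ are $k$-local; we may assume that all
members of $C_k$ above $\min B$ cut both. Call $F$ {\em correct} at a
$k$-interval $I$ if $B\cap I\subseteq B_F$.

For $\alpha\in\Gamma$ consider the local family of functions that are constant
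on each $k$-interval $I$, with a value of the form
$\{s_\beta\rest(B\cap I)\mid\beta\in F\}$ where $\alpha\in F$ and $F$ is
correct at $I$. Any finitely many of these families are satisfied by one
function, and so by (U3) all of them are. This gives finite sets $F(I)$, each
empty or correct at $I$, with the following property: for every
$\alpha\in\Gamma$ and almost all $y$, the selector $s_\alpha$ agrees on
$B\cap I_k(y)$ with some $s_\beta$, $\beta\in F(I_k(y))$.

Let $D'$ consist of the finite selectors with domain included in $B$ that
agree with some $s_\beta$, $\beta\in F(I)$, on each $k$-interval $I$ which
their domain meets. This $\beta$ is unique, by correctness. Every $s_\alpha$
$(\alpha\in\Gamma)$ satisfies $D'$, so $D'$ can be added to the state. A stack
from $D'$ determines a set of indices on each such interval. Let
$S'_\varepsilon$ consist of the $(r-1)$-stacks from $D'$ for which all these
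sets have $\chi$-color $\varepsilon$. The inductive hypothesis applies to
$D',S'_0,S'_1$, and gives $\varepsilon$ and $H$; we may take $H\subseteq D'$.

Consider an $r$-stack from $H$. By monotonicity, the largest index belongs to
the same coordinate on all intervals. Deleting this coordinate leaves a member
of $S'_\varepsilon$. By correctness, the restriction of the stack to each
$k$-interval is in $S_\varepsilon$. Hence so is the stack. \qed

\begin{claim}\label{three}
For every state $\calD$ there are three sets, any two of which form a pair in
$\calE_d$, such that each of them contains almost all values of infinitely
many selectors that satisfy all members of $\calD$ and are distinct modulo
$U$.
\end{claim}
{\bf Proof.} Let $K$ be the set of limits of the selectors that satisfy all
members of $\calD$. It is closed by (\ref{sat}). Suppose that $K$ is compact.
By regularity there is an open $O\supseteq K$ whose closure misses a member of
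$\calG$. Each $D\in\calD$, being positive, is satisfied by a selector with
almost all values outside $d^{-1}[O]$. By (U3) a single such selector
satisfies them all, and its limit is in $K\setminus O$. This is absurd.

So $K$ is countably compact but not compact, and therefore has infinitely many
non-isolated points. Take open neighborhoods of three of them with pairwise
disjoint closures, and pull these back by $d$. \qed

Let $N$ be given by (U5) for $\calE_d$ and the set $\calP$ of positive local
families. The conclusions of the last three claims reflect to $N$. In $N$,
build an increasing continuous sequence of states of length $\omega_2$, and
let $p$ be its union. Since ${\mathfrak c}=\aleph_2$ there, Claims
\ref{diagonal} and \ref{homog} allow us to arrange (R1) and (R2). For (R2),
let $S_0$ consist of the functions all of whose restrictions to members of
$\rho$ are in $Y$, and $S_1$ of those with no such restriction in $Y$. Lemma
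\ref{facts}(d) supplies the hypothesis of Claim \ref{homog}. By reversing
tuples we get (R2) for the reverse order of $\omega$ as well.

It remains to check (R3) for one of these two orders. Let $s$ be a selector in
$N$. By (R2) for singletons and by positivity, either some member of $p$ lies
pointwise above $s$, or some member lies pointwise below it. Given a state in
our sequence, take the three sets of Claim \ref{three}. For two of them,
infinitely many of the corresponding selectors lie on the same side of $p$.
Choose $\prec$ so that this is the lower side.

Given $n$, take $2n$ of these selectors for each of the two sets, and list all
$4n$ in $\prec$-increasing order modulo $U$. The first half contains at least
$n$ selectors for one set, and then the second half contains at least $n$ for
the other. The same set comes first for infinitely many $n$, and this gives
(R3) for the given state. One of the two orders works for cofinally many
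states, and hence for all of them.

Thus $p$ is a Ramsey filter for $\calE_d\cap N$, contrary to (U5) and Lemma
\ref{noarray}. We have proved that (U1)--(U5) exclude Nyikos spaces.

\subsection{A Ramsey filter gives a type}

We turn to the construction of the model. In this subsection assume
(U1)--(U3) and ${\mathfrak c}=\aleph_2$. A {\em type} is a filter $\calT$ of
local families of finite codes, all of them big, with the following
properties.
\begin{enumerate}
\item[(T1)] For each $B\in U$, the family of finite codes with domain included
in $B$ is in $\calT$.
\item[(T2)] If a local family $T'$ of codes is not in $\calT$, then
$T\cap T'$ is not big for some $T\in\calT$.
\item[(T3)] Every $\omega$-sequence from $\calT$ has a diagonal in $\calT$.
\end{enumerate}
For example, by (U1) and (U3), the families satisfied by a fixed total code
form a type. A type is {\em Lusin for $\calE$} if for unboundedly many $j$
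there are $(E_0,E_1)\in\calE$ and $T\in\calT$ such that (\ref{segments}) holds
for all $c\in T$ and $y\in\dom c$.

\begin{lemma}\label{type}
If there is a Ramsey filter for $\calE$, then there is a Lusin type for
$\calE$.
\end{lemma}
{\bf Proof.} Let $(\prec,p)$ be the filter. A code $t$ {\em prolongs} a
function $f$ with the same domain if each $f(y)$ is an initial segment of
$t(y)$. Call a local family $T$ of codes {\em rich} if for all $r$, $\rho$ and
$H\in p$, some $r$-stack from $H$ with domain in $\rho$ is prolonged by a
member of $T$. It suffices to check this for large $r$. By (R3) such stacks
exist, with domain inside any given $B\in U$. So by (R2), $T$ is rich iff for
all $r$ and $\rho$ there is $H\in p$ for which {\em all} these stacks are so
prolonged. Rich families are big, and the family of all finite codes is rich.

We build an increasing continuous chain
$\langle\calT_\xi\mid\xi<\omega_2\rangle$ of sets of rich families, each of
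size at most $\aleph_1$ and closed under finite intersections. There are two
kinds of steps.

{\em Deciding a local family $T'$.} If $T\cap T'$ is rich for all
$T\in\calT_\xi$, add $T'$. This is always the case for the families in (T1).
Otherwise there are $T\in\calT_\xi$, $r$, $\rho$ and $H\in p$ such that no
$r$-stack from $H$ with domain in $\rho$ is prolonged by a member of
$T\cap T'$. Add the family $P$ of codes whose first $r$ coordinates form a
stack from $H$. Its intersection with any rich family is rich, and
$T\cap P\cap T'$ is not big.

{\em Diagonalizing a decreasing sequence $\langle T_q\rangle$ from
$\calT_\xi$.} We shall secure an instance of (\ref{segments}) at the same
time. Take $k>\xi$ of cofinality $\omega_1$ such that all members of
$\calT_\xi$ are $k$-local. By starting with the family of all finite codes and
repeating terms, we may assume that every member of $C_k\setminus q$ cuts
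$T_q$.

For $T\in\calT_\xi$, $\rho$ of level $<k$ and $n\geq1$, choose
$H_{T,\rho,n}\in p$ such that all $n$-stacks from it with domain in $\rho$ are
prolonged by members of $T\cap T_n$. Apply (R3) to these at most $\aleph_1$
families. We get $(E_0,E_1)$ and, for each $n$, selectors
$s^n_1,\dots,s^n_{2n}$ and $L_n\in p$. Let $B_{T,\rho,n}\in U$ witness that
these selectors satisfy $H_{T,\rho,n}$ and have the stated order and values.
By (R1) there are $H_{T,\rho}\in p$ and $h_{T,\rho}$ such that the members of
$H_{T,\rho}$ with domain above $h_{T,\rho}(n)$ are in $H_{T,\rho,n}\cap L_n$.
By Lemma \ref{facts}(c), fix $j>k$ such that for all $T$ and $\rho$,
\begin{equation}\label{slow}
h_{T,\rho}(a_j(y))<y\quad\mbox{and}\quad y\in B_{T,\rho,a_j(y)}\qquad
\mbox{a.e.}
\end{equation}
Let $T^*$ consist of the codes in $\Delta_j(T_q)$ that satisfy
(\ref{segments}) everywhere. It is a diagonal, and by our assumption on cuts
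it is $k$-local.

We must show that $T\cap T^*$ is rich for each $T\in\calT_\xi$. Let $r$ and
$H\in p$ be given. By (R3) there are selectors $s_0\succ\dots\succ s_{r-1}$
(a.e.) that satisfy $H$ and every $H_{T,\rho}$. For late $y$ put $n=a_j(y)$,
and define a sequence $f(y)$ of length $n$ by
\[ f(y)(l)=\begin{cases}
s_l(y)&\mbox{if }l<r,\\
s^n_{2n-l}(y)&\mbox{if }r\leq l<a_{j+1}(y),\\
s^n_{n-l}(y)&\mbox{if }a_{j+1}(y)\leq l<n.
\end{cases} \]
Then $f$ satisfies (\ref{segments}) a.e. Let $\rho$ have level $<k$. On a late
$u\in\rho$ both $n=a_j(y)$ and $a_{j+1}(y)$ are constant. So by (\ref{slow}),
for all $u\in\rho$ inside some member of $U$, $f\rest u$ is an $n$-stack from
$H_{T,\rho,n}$. It is therefore prolonged by a member of $T\cap T_n$, and this
code is in $T^*$.

The finite sets $u$ for which $f\rest u$ is prolonged by a member of
$T\cap T^*$ form a $k$-local family. By Lemma \ref{facts}(e), it contains all
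finite subsets of some $B\in U$. We may assume that on these subsets the first
$r$ coordinates of $f$ form stacks from $H$. As $B$ is large, this proves
richness, and we add $T^*$.

Treat every local family and every sequence in the course of the recursion.
The filter generated by $\bigcup_\xi\calT_\xi$ is then a Lusin type. \qed

\subsection{Realizing a type preserves tameness}

A nondecreasing $x\in\omega^\omega$ is {\em $k$-tame} if the set
\[ A_k(x)=\{y\mid x(a_k(y))<b_k(y)\} \]
is large. It is then $k'$-tame for all $k'>k$, since
$A_k(x)\subseteq^*A_{k'}(x)$. A model is {\em tame} if each of its
nondecreasing functions is $k$-tame for some $k$. The model $W$ is tame,
because $A_{j+1}(x)$ is cofinite for $x\in W_j$. This strong form of the
unboundedness of the functions $b_k$ is what we shall preserve.

\begin{lemma}\label{tame}
\begin{enumerate}
\item[(a)] Tameness is preserved by c.c.c.\ posets of size at most $\aleph_1$,
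and at limit stages of finite support c.c.c.\ iterations.
\item[(b)] In a tame model, for every large $B$ and every $h\in\omega^\omega$
there is $k$ such that $B'=\{y\in B\mid h(y)<b_k(y)\}$ is large.
\end{enumerate}
\end{lemma}
{\bf Proof.} (a) That $A_k(x)$ includes a member of a given shape is witnessed
by finitely many values of $x$. So a name $\dot x$ is forced to be $k$-tame if
every condition begins a sequence of successive extensions that interprets
$\dot x$ as a $k$-tame function. In a small poset, choose one interpretation
for each condition, and take $k$ large enough for all of them.

At a limit of cofinality $\omega$, fix a cofinal sequence of stages, and at
each of them fix a name for an interpretation of $\dot x$ in the remaining
forcing. By the c.c.c., all these names are forced to be $k$-tame for a single
$k$. Every condition belongs to one of these stages, so the same reasoning
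applies. Other limits add no reals.

(b) We may assume that $h$ is increasing and $h(y)\geq y$. For a shape
$\sigma$ let $x_\sigma(a)$ be the least value of $h(\max u)$ for
$u\in\sigma$, $u\subseteq B\setminus a$. There are at most $\aleph_1$ shapes
of each level. So there is $k$ of cofinality $\omega_1$ such that $x_\sigma$
is $k$-tame for every $\sigma$ of level $<k$. In each $k$-interval of the
large set $A_k(x_\sigma)$, the set $B'$ includes a member of $\sigma$. By
Lemma \ref{down}, $B'$ is large. \qed

Assume again (U1)--(U3), and let $\calT$ be a type. For a set $Y$ of nonempty
finite codes, let $T_k(Y)$ be the family of finite codes that have no
restriction in $Y$ whose domain lies in a single $k$-interval. Call $Y$ {\em
null} if $T_k(Y)\in\calT$ for all $k$. The following facts are immediate.
\begin{enumerate}
\item The null sets form an ideal, which contains the complement of every
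member of $\calT$. If $Y$ is null, so is the set of codes with a restriction
in $Y$.
\item For each shape $\tau$, the set of codes with domain in $\tau$ is not
null.
\item If $Y$ is not null, then by (T2) there are $T\in\calT$ and a shape
$\tau$ such that every member of $T$ with domain in $\tau$ has a restriction
in $Y$.
\end{enumerate}

Write $t^\frown u$ for the union of finite codes when the domain of $u$ lies
above that of $t$. A condition in the poset $Q(\calT)$ is a set $\calA$ of
end-extensions of a finite code, its {\em stem}, such that:
\begin{enumerate}
\item $\calA$ contains the stem and is closed under initial segments that
extend the stem.
\item For each $t\in\calA$, the set $\{u\mid t^\frown u\notin\calA\}$ is null.
\end{enumerate}
Stronger conditions are subsets. The intersection of two conditions with the
same stem is a condition, so $Q(\calT)$ is $\sigma$-centered. Any member of a
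condition can be made the stem of an extension.

Let $c$ be the union of the stems in the generic filter. By fact 2, $\dom c$
is large. For $T\in\calT$ the set $\{t^\frown u\mid u\in T\}$ is a condition,
by fact 1 and because arbitrarily large numbers cut $T$. Hence all finite
restrictions of $c$ with late domain are in $T$. In particular, $\dom c$ is
almost included in every member of $U$, and if $\calT$ is Lusin for $\calE$
then $c$ is a Lusin array for $\calE$.

\begin{lemma}\label{preserve}
The extension by $Q(\calT)$ is tame.
\end{lemma}
{\bf Proof.} Let $\dot x$ name a nondecreasing function. Put ${\rm
rk}_n(t)=0$ if some condition with stem $t$ decides $\dot x(n)$. In this case
fix such a condition $\calA_{t,n}$, and let $x_{t,n}$ be the value. In
general, put ${\rm rk}_n(t)\leq\beta$ if $\{u\mid{\rm
rk}_n(t^\frown u)<\beta\}$ is not null. Every $t$ has a rank. For otherwise,
the end-extensions of $t$ none of whose initial segments extending $t$ has a
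rank would form a condition, and no extension of it could decide $\dot x(n)$.
The ranks are bounded by a countable ordinal. Let $e\in W_0$ map this ordinal
injectively into $\omega$.

A {\em position} is a triple $(F,t,n)$, where $F$ is a finite set of pairs
$(t',n')$ of rank $0$, $t$ belongs to $\calA_{t',n'}$ for all these pairs, and
${\rm rk}_n(t)>0$. A {\em move} from it is a code $u$ such that $t^\frown u$
is still in all these conditions and has smaller $n$-rank. The set of moves
from a position is not null. We say that codes and numbers are {\em below $a$}
if the domains are included in $a$ and the numbers are at most $a$. There are
finitely many positions below $a$.

By fact 3, (T3) and Lemma \ref{shapes}(c), there are $T\in\calT$, a shape
$\sigma$ and a function $h$ with the following property.
\begin{equation}\label{moves}
\begin{minipage}{118mm}
Every member of $T$ whose domain is a member of $\sigma$ with minimum at least
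$h(a)$ includes a move from every position below $a$.
\end{minipage}
\end{equation}
Take $i$ above the level of $\sigma$ with $h(a_i(y))\leq y$ a.e. Let $h'(b)$
bound all values $e({\rm rk}_n(t))$ and $x_{t,n}$ for $t,n$ below $b$. Take
$j>i$ with $h'(b_i(y))<b_j(y)$ a.e. Let $\pi$ be the shape of the $j$-rule
that calls singletons, and stops at $(J_0,\dots,J_m)$ if there are no ordinals
$\beta_0>\dots>\beta_m$ with $e(\beta_l)\leq\max J_l$ for all $l$. By
K\"onig's lemma this is a rule.

We claim that $\dot x$ is forced to be $(j+1)$-tame. Let a condition $\calA$
with stem $t_0$ and a shape $\tau$ be given. Take $k>j+1$ above the level of
$\tau$, and put $Y=\{u\mid t_0{}^\frown u\notin\calA\}$. By (T1) and (U3),
some code $f$ satisfies $T\cap T_k(Y)$. Let $B\in U$ witness this, with
$h(a_i(y))\leq y$ for all $y\in B$. By Lemma \ref{facts}(a), the set
\[ B'=\{y\mid B\cap I_i(y)\mbox{ includes a member of }\sigma,\mbox{ and }
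h'(b_i(y))<b_j(y)\} \]
is in $U$. So is the union of the $(j+1)$-intervals in which $B'$ includes a
member of $\pi$. Choose $v\in\tau$ inside this union. We take it so late that
the $(j+1)$-intervals meeting it lie above $\dom t_0$ and within one
$k$-interval, and the partitions into $i$-, $j$- and $(j+1)$-intervals are
nested there.

Start with $t=t_0$ and $F=\emptyset$, and go through the $(j+1)$-intervals
$[a,b)$ that meet $v$, from left to right. In each of them take
$\{y_0<\dots<y_m\}\in\pi$ inside $B'$. For $l=0,1,\dots$, as long as ${\rm
rk}_a(t)>0$, append to $t$ a move from $(F,t,a)$ which is a restriction of
$f\rest(B\cap I_i(y_l))$. This is possible by (\ref{moves}), since the
position is below $a_i(y_l)$. The new rank $\beta_l$ satisfies
$e(\beta_l)\leq h'(b_i(y_l))<b_j(y_l)$. By the definition of $\pi$, we reach
rank $0$ before the $y_l$ run out. At that moment
$x_{t,a}\leq h'(b_i(y_m))<b$. Add $(t,a)$ to $F$ and pass to the next
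interval.

At the end, $t\setminus t_0$ is a restriction of $f\rest B$ with domain in a
single $k$-interval. As $f\rest B$ has all its finite restrictions in
$T_k(Y)$, we get $t\in\calA$. So $\calA$ and the conditions indexed by $F$
have a common extension with stem $t$. It forces
$v\subseteq A_{j+1}(\dot x)$. \qed

\subsection{The iteration}

Let $V_\alpha$ be the model after $\alpha$ steps, so that $V_{\omega_2}=W$.
All iterands will have size at most $\aleph_2$. Hence
$2^{\aleph_0}=2^{\aleph_1}=\aleph_2$ in $V_\alpha$ for
$\omega_2\leq\alpha<\omega_3$, and ${\mathfrak c}=\aleph_3$ at the end. We
keep every $V_\alpha$ tame. Step $\alpha\geq\omega_2$ adds a large set
$g_\alpha$ almost included in all earlier ones, and $U_\alpha$ denotes the
filter generated in $V_\alpha$ by the cofinite sets and the earlier
$g_\beta$.

A {\em task} is a pair $(\calD,h)$, where $\calD$ is a set of at most
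$\aleph_1$ local families and $h\in\omega^\omega$. By the usual bookkeeping,
every task in $V_\alpha$ is assigned to a step outside $S$ between $\alpha$
and $\alpha+\omega_2$. Coding names by ordinals, we use $\diamondsuit(S)$ to
get sets $\calE_\delta\in V_\delta$ $(\delta\in S)$ of pairs of subsets of
$\omega$, such that every such set $\calE$ in the final model has
$\calE\cap V_\delta=\calE_\delta$ for stationarily many $\delta\in S$.

{\em Step $\alpha\notin S$.} Let $(\calD,h)$ be the assigned task. The filter
$U_\alpha$ has a base of size at most $\aleph_1$. For $B$ in this base,
consider the family of all finite functions with domain included in $B$, and
let $\calD_0$ be the set of these families. Put $\calD'=\calD\cup\calD_0$ if
all finite intersections from this set are big, and $\calD'=\calD_0$
otherwise.

A condition is a triple $(t,n,F)$, where $t$ is a function with
$\dom t\subseteq n$, and $F\subseteq\calD'$ is a finite set of families cut by
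$n$. It is extended by $(t',n',F')$ if $n'\geq n$, $F'\supseteq F$,
$t'\rest n=t$, and $t'\setminus t$ belongs to every member of $F$. The cuts
make this relation transitive. The poset is $\sigma$-centered and has size at
most $\aleph_1$, so the extension is tame. By density, the generic function
has a large domain, and each member of $\calD'$ contains all its finite
restrictions with late domain. By Lemma \ref{tame}(b), choose $k$ and a large
subset $g_\alpha$ of this domain on which $h<b_k$.

{\em Step $\delta\in S$.} Every task in $V_\delta$ has already been treated,
and so $U_\delta$ has properties (U2) and (U3). It has (U1) since
${\rm cf}(\delta)=\omega_2$. It is an ultrafilter: given a set, either it or
its complement has large intersection with every member of $U_\delta$, and
then (U3), applied to the family of its finite subsets, puts it in $U_\delta$.

If there is a Lusin type for $\calE_\delta$ in $V_\delta$, let $\calT$ be one;
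otherwise let $\calT$ be any type. Force with $Q(\calT)$, and let $g_\delta$
be the domain of the generic code. The extension is tame by Lemma
\ref{preserve}.

Limit stages are tame by Lemma \ref{tame}(a), so the iteration can be carried
out. In the final model, $U=U_{\omega_3}$ is an ultrafilter with (U1)--(U3)
for the reasons just given. It has (U4) because it is generated by a
$\subseteq^*$-decreasing sequence of length $\omega_3$.

Finally, let $\calE$ and $\calP$ be as in (U5). The sets
$H(\omega_2)^{V_\alpha}$ have size $\aleph_2$. They form a chain, continuous
at cofinality $\omega_2$, whose union is $H(\omega_2)$. Close off under names
for Skolem functions and under the antichains that decide membership in the
predicates. This gives a club such that, for every $\delta\in S$ in it, the
restrictions of $U,\calE,\calP$ to $V_\delta$ belong to $V_\delta$, and
$H(\omega_2)^{V_\delta}$ is elementary for them. Choose such a $\delta$ with
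$\calE_\delta=\calE\cap V_\delta$, and put $N=V_\delta$. If $N$ has a Ramsey
filter for $\calE_\delta$, then by Lemma \ref{type} it has a Lusin type, and
step $\delta$ added a Lusin array for $\calE$. This proves (U5), and with it
Theorem \ref{main}. \qed

\end{document}
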